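# The Hempel distance of a strongly irreducible Heegaard splitting is computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that takes a Heegaard diagram of a closed orientable 3-manifold and outputs $\max\{d,2\}$, where $d$ is the Hempel distance of the splitting. Previously $d$ could be computed only up to an additive error depending on the genus. The proof uses two further new results about splittings of distance at least three: their Goeritz groups are finite, and their two disk sets have uniformly bounded overlap in the curve graph of every subsurface.

## 1. Introduction

Let $M=V\cup_S W$ be a Heegaard splitting of genus $g\ge2$ of a closed orientable 3-manifold. A *meridian* of $V$ is an essential simple closed curve in $S$ that bounds a disk in $V$. Write $\mathcal D(V)$ for the set of meridians. Hempel [He] defined the *distance* $d(V,W)$ as the distance from $\mathcal D(V)$ to $\mathcal D(W)$ in the curve graph $\mathcal C(S)$. The splitting is *strongly irreducible* if $d\ge2$. We have $d\le2$ exactly when some curve is disjoint from a meridian of each side. This is the *disjoint curve property*.

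The *Goeritz group* $G(V,W)\le \mathrm{MCG}(S)$ consists of the mapping classes that extend over both handlebodies.

### Previous results

Qiu, Zou and Guo [QZG] constructed splittings of every genus $g\ge 2$ and every exact distance $n\ge2$. Determining the distance of a *given* splitting is harder. The distance between two curves is computable (Leasure; Shackleton [Sh]), but disk sets have infinite diameter. The best general result is due to Masur and Schleimer [MS]: in each genus there is an algorithm that computes $d$ with an error bounded in terms of $g$. Hempel [He] gave a checkable sufficient condition for $d\ge3$.

Minsky asked when $G(V,W)$ is finite, and when it injects into $\mathrm{MCG}(M)$ [Go, §5]. Namazi [Na] proved finiteness for large distance, and Johnson [Jo] proved both properties for $d\ge4$. Infinite Goeritz groups occur at distance two. Distance three was left open; see [IK].

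### New results

**Theorem A.** *There is an algorithm which, given a Heegaard diagram of any genus $g\ge2$, outputs $\max\{d(V,W),2\}$. In particular, the disjoint curve property is decidable, and the distance of a strongly irreducible splitting is computable exactly.*

**Theorem B.** *If $d(V,W)\ge3$, then $G(V,W)\to\mathrm{MCG}(M)$ is injective, and $G(V,W)$ is finite.*

**Theorem C.** *There is a constant $B=B(g)$ with the following property. Suppose $d(V,W)\ge3$, and let $Y$ be $S$ or a connected essential subsurface other than a pair of pants. If $D,D'\in\mathcal D(V)$ and $E,E'\in\mathcal D(W)$ all cut $Y$, then*
$$d_Y(D,D')+d_Y(E,E')\le d_Y(D,E)+d_Y(D',E')+B .$$

**Corollary D.**

1. *The distance is computable for all splittings of genus two, and for all splittings of closed non-Haken hyperbolic manifolds.*
2. *Among splittings of distance at least three, the homeomorphism problem is decidable and the Goeritz group is computable.*

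We do not distinguish the distances $0$, $1$ and $2$ in general, and we give no bound on running time.

Section 2 proves Theorem B. Section 3 collects facts about subsurfaces, and Section 4 deduces Theorem C from Theorem B. Section 5 uses Theorem C to show that every true inequality $d>n\ge2$ has a finite certificate.

## 2. Proof of Theorem B

Like Johnson [Jo], we compare a moving sweepout with a fixed one, following Rubinstein and Scharlemann [RS]. The new ingredient is a degree argument in the full three-parameter family.

### 2.1 Positions

A *position* is a pair $(k_1,k_2)$ of diffeomorphisms of $M$. Write $S_i,V_i,W_i$ for the images of $S,V,W$ under $k_i$, and put $\Gamma=S_1\cap S_2$. Through $k_1^{-1}$ and $k_2^{-1}$, a loop in $\Gamma$ determines a *first* and a *second* free homotopy class in $S$. A position receives the label

- $\alpha$ if $\Gamma$ contains a loop whose two classes are the same essential simple closed curve $c$;
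- $\beta$ if $\Gamma$ contains a loop with first class in $\mathcal D(V)$ and second class trivial;
- $\gamma$ if $\Gamma$ contains a loop with first class trivial and second class in $\mathcal D(W)$.

Suppose that $S_1$ and $S_2$ are transverse and that every circle of $\Gamma$ bounds a disk in both. Let $S_i^0$ be the closure of the genus $g$ component of $S_i\setminus\Gamma$.

If $S_2^0\subset W_1$, we can cap it off in a thin collar of $S_1$. Cap each boundary circle with a parallel copy of the disk it bounds in $S_1$, placing inner disks farther from $S_1$. This gives a closed embedded surface $\hat S_2\subset\operatorname{int}W_1$, parametrized by $S$ by extending $k_2$ over the caps. If $S_1^0\subset V_2$, define $\hat S_1\subset \operatorname{int}V_2$ in the same way.

Call such a position *parallel* if both inclusions hold and:

- $\hat S_2$ and $S_1$ cobound a product region in which their parametrizations are homotopic;
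- the same holds for $\hat S_1$ and $S_2$.

**Lemma 2.1.** *Let $p$ be a position in which $\Gamma$ lies in an open disk in each $S_i$. Among the transverse positions near $p$, either all are parallel or none is.*

*Proof.* Let $P\subset S_2$ be the complement of the disk. It remains disjoint from $S_1$ in nearby positions. Given two nearby transverse positions, identify their copies of $S_1\cup P$ by a small ambient isotopy.

Suppose the first is parallel. Then $P\subset W_1$ and $P$ carries $\pi_1W_1$, so the exterior of $P$ in $W_1$ is irreducible. Each of the two surfaces $\hat S_2$ is the union of $P$ and a disk in this exterior. The disks have the same boundary, so they are isotopic. The same argument applies to $\hat S_1$. ∎

Say that a position has *order at most $v$* if $S_1$ and $S_2$ have at most $v$ tangencies, each of type $A_1$, $A_2$ or $A_3$. That is, near a tangency $\Gamma$ is given by $y^2\pm x^{j+1}=0$ with $1\le j\le3$. Then $\Gamma$ is a finite graph with at most $v$ four-valent vertices, and its other points are two-valent or isolated. In a nearby transverse position, each four-valent vertex is resolved into two arcs, and small circles may appear.

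Every loop of intersection in a sufficiently close position can be pushed into $\Gamma$ without changing its two classes. Hence:

$(*)$ *A position of finite order has every label that occurs arbitrarily close to it.*

**Lemma 2.2.** *Suppose $p$ has finite order, has no label, and is a limit of parallel positions. Then all transverse positions near $p$ are parallel.*

*Proof.* Join two transverse positions near $p$ by a generic path near $p$. By $(*)$, no position on the path has a label. The path is transverse except at finitely many times, at each of which there is a single Morse tangency. We show that being parallel persists across each of these.

If $\Gamma$ is inessential in both surfaces at the tangency, apply Lemma 2.1. Otherwise the tangency is a saddle that joins a circle $\omega$ of the parallel position to itself. Just before the tangency there is a small bigon with sides $b_i\subset S_i$, corners on $\omega$, and interior disjoint from $S_1\cup S_2$. Join its corners by an arc $a\subset\omega$ and put $c_i=a\cup b_i$.

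At the tangency, $c_1$ and $c_2$ become a single loop of $\Gamma$. At least one $c_i$ is essential in $S_i$. Whenever $c_i$ is essential, it lies in $S_i^0$.

*Suppose both are essential.* The bigon, together with the vertical strip from $a$ to the cap over $\omega$, is an annulus from $c_1\subset S_1$ to the copy of $c_2$ in $\hat S_2$. Its interior misses $\hat S_2$, since no cap lies over the interior of $S_1^0$. So the annulus lies in the product region, and the two classes agree. This is label $\alpha$.

*Suppose only $c_1$ is essential.* Since $b_1\subset S_1^0\subset V_2$, the bigon lies in $V_2$. Thus $c_1$ is homotopic in $V_2$ to the trivial curve $c_2$. The product region between $\hat S_1$ and $S_2$ now shows that the first class is trivial in $V$. By Dehn's lemma, this is label $\beta$.

*If only $c_2$ is essential,* the symmetric argument gives label $\gamma$. Each case is a contradiction. ∎

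**Lemma 2.3.** *Let $p$ be a limit of parallel positions, of order at most three, with labels $\alpha$ and $\beta$. Suppose that $p$ also has label $\gamma$, or that it has order at most two. Then the curve $c$ of label $\alpha$ is disjoint from a meridian of $V$. The same holds with $(\beta,\gamma,V)$ replaced by $(\gamma,\beta,W)$.*

*Proof.* A nearby parallel position resolves $\Gamma$ into circles that are null-homotopic in both surfaces. Cone off the corresponding closed paths in $\Gamma$. A component $\Gamma'$ with $v$ four-valent vertices becomes homotopy equivalent to a connected graph with $v$ edges. So both maps $\pi_1\Gamma'\to\pi_1S_i$ factor through one free group $\Phi$ of rank at most $v$.

The image of $\Phi$ in $\pi_1S_1$ has at most three generators, so it is free. We claim that its rank is at most two. This is clear if $v\le2$. If $v=3$, all other components of $\Gamma$ are inessential in both surfaces, so the loop of label $\gamma$ lies in $\Gamma'$. That loop is nontrivial in $\Phi$ and trivial in $S_1$. Free groups of finite rank are Hopfian, so the claim follows.

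Let $D$ be the meridian of label $\beta$. If the loops for $c$ and $D$ lie in different components of $\Gamma$, then $i(c,D)=0$. Otherwise both lie in the subsurface of $S_1$ filled by one component. By the claim, this is an annulus, a pair of pants or a one-holed torus. In the first two cases $i(c,D)=0$. In the third, the boundary of the torus is a meridian disjoint from $c$. ∎

### 2.2 A cube of positions

Assume $d(V,W)\ge3$. Let $h_r$, $0\le r\le 1$, be an isotopy of $M$ with $h_0=\mathrm{id}$ and $h_1(V)=V$. Suppose, for a contradiction, that $\phi=h_1|_S$ is not isotopic to the identity.

Fix a sweepout $f:M\to[-1,1]$. The sets $f^{-1}(-1)$ and $f^{-1}(1)$ are spines of $V$ and $W$, and their complement is $S\times(-1,1)$. Write $S(t)$, $V(t)$, $W(t)$ for the level, sublevel and superlevel sets. We may assume that $h_1=\phi\times\mathrm{id}$ on $S\times[-\frac12,\frac12]$. Call $r$ *tame* if
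$$V(s-\tfrac18)\subset \operatorname{int}h_rV(s)\quad\text{and}\quad h_rV(s)\subset\operatorname{int}V(s+\tfrac18)\qquad\text{for }s=0,\pm\tfrac12 .$$
This is an open condition, and it holds at $r=0,1$.

Choose three points in one edge of each spine. After perturbing the isotopy, neither $f\circ h_r$ nor $f\circ h_r^{-1}$ is constant on either triple for any non-tame $r$. This is possible because constancy on a triple has codimension two.

By compactness, we can choose $\rho\in(\frac34,1)$ so close to $1$ that the following holds for non-tame $r$. Each surface $h_rS(s)$ misses one of the three small meridians of $V(-\rho)$ encircling the chosen points, and each $S(t)$ misses one of their images under $h_r$. The same holds for $W(\rho)$.

Now append an isotopy, stationary on $S\times[-\frac12,\frac12]$, to make $h_1=\phi\times\mathrm{id}$ on $S\times[-\rho,\rho]$. All the added times are tame.

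For $q=(r,s,t)$ in $Q=[0,1]\times[-\rho,\rho]^2$, consider the position with
$$V_1=V(t),\qquad V_2=h_rV(s),$$
and the evident parametrizations. Call $s=-\rho$ and $t=-\rho$ the *$V$-faces*. Call $s=\rho$ and $t=\rho$ the *$W$-faces*. Every $q$ in a $V$-face satisfies one of the following:

- **(a)** $\Gamma$ misses a meridian of $V_1$ in $S_1$, or a meridian of $V_2$ in $S_2$.
- **(b)** $q$ lies in no $W$-face, and $S_1\cup V_2$ lies inside a handlebody in which $V_2$ is $\pi_1$-injective.

For non-tame $r$, (a) holds by the choice of $\rho$. For tame $r$, either $\Gamma$ is empty, or $s\le-\frac12$ and $t\le-\frac38$. In the second case (b) holds, with the handlebody $h_rV(0)$.

Condition (b) excludes label $\gamma$, since the second class of such a loop would be a meridian of both $W$ and $V$. The symmetric statements hold on the $W$-faces, with $\beta$ excluded.

Let $\Delta_0$ and $\Delta_1$ be the diagonals $s=t$ in the faces $r=0$ and $r=1$. Perturb the family on $Q\setminus(\Delta_0\cup\Delta_1)$ by an amount tending to zero at the diagonals. A tangency of type $A_j$ has codimension $j$, and all tangencies other than $A_1,A_2,A_3$ have codimension at least four. By multijet transversality we can therefore arrange, off the diagonals, that:

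- every position has order at most three;
- every position on a $V$-face or $W$-face has order at most two;
- transverse positions are dense.

A small enough perturbation preserves the alternative (a) or (b). It also keeps $S_1$ and $S_2$ disjoint at the off-diagonal points of the faces $r=0,1$.

### 2.3 The degree argument

Let $\Omega\subset Q$ be the closure of the set of parallel positions, and let $\Sigma$ be its frontier in $Q$.

In the face $r=0$, points with $s>t$ are interior to $\Omega$, and points with $s<t$ are outside $\Omega$. So $\Sigma$ meets this face in $\Delta_0$.

The face $r=1$ misses $\Omega$. Near that face, $S_2$ is a graph over $S_1$. If such a position were parallel, $\hat S_2$ would be isotopic to a level surface parametrized by $\phi$, forcing $\phi\simeq\mathrm{id}$.

Give the points of $\Delta_0$ the label $\alpha$ only. Labels $\beta$ and $\gamma$ do not occur near $\Delta_0$, since there the two classes of any loop agree. Define the following subsets of $\Sigma$:

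- $A$ consists of the points with label $\alpha$;
- $B_V$ consists of the points that have label $\beta$ or lie in a $V$-face;
- $B_W$ consists of the points that have label $\gamma$ or lie in a $W$-face.

These sets are closed by $(*)$, and they cover $\Sigma$ by Lemma 2.2.

*Claim: $A\cap B_V\cap B_W=\emptyset$.*

A common point $q$ cannot lie on $\Delta_0$. Let $c$ be the curve of its label $\alpha$. If $q$ has label $\beta$, then Lemma 2.3 applies because $q\in B_W$. If $q$ lies in a $V$-face, then $q\in B_W$ rules out (b), so (a) holds. In both cases $c$ is disjoint from a meridian of $V$. Symmetrically, $c$ is disjoint from a meridian of $W$. This contradicts $d\ge3$ and proves the claim.

By Tietze's theorem there is a continuous $\theta:Q\to\mathbb R$ that equals $-1$ on $A\cap B_V$, equals $1$ on $A\cap B_W$, and equals $s/\rho$ on $\Delta_0$. Put
$$u=\operatorname{dist}(\cdot,Q\setminus\Omega)-\operatorname{dist}(\cdot,\Omega),\qquad w=\operatorname{dist}(\cdot,B_V\cup B_W)-\operatorname{dist}(\cdot,A).$$
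If $u(q)=w(q)=0$, then $q\in A\cap(B_V\cup B_W)$, so $\theta(q)\neq0$. Hence $(u,\theta,w)$ maps $Q$ into $\mathbb R^3\setminus\{0\}$, and its restriction to $\partial Q$ has degree zero.

On the other hand, a point of $\partial Q$ mapping to the ray $\{u=\theta=0,\ w>0\}$ lies in $\Sigma\setminus(B_V\cup B_W)$, and therefore on $\Delta_0$. So the only such point is the midpoint of $\Delta_0$. Near it in $\partial Q$, the function $u$ has the sign of $s-t$, and where $u=0$ the function $\theta$ has the sign of $s+t$. The degree is thus $\pm1$, a contradiction.

This proves injectivity. The manifold $M$ is hyperbolic by [He] and geometrization, so $\mathrm{MCG}(M)$ is finite [GMT]. Theorem B follows. ∎

## 3. Meridians and subsurfaces

A *domain* is $S$ or a connected essential subsurface other than a pair of pants. An *interior curve* of a domain is a nonperipheral curve in it, or its core if it is an annulus. We write $\pi_Y$ for subsurface projection, $d_Y(a,b)=\operatorname{diam}(\pi_Ya\cup\pi_Yb)$, and $(a|b)_x$ for the Gromov product. We use the following standard facts.

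**(F1)** [MM1, MM2] Each $\mathcal C(Y)$ is hyperbolic. A geodesic in $\mathcal C(Y)$ all of whose vertices cut a proper domain $Z\subset Y$ has uniformly bounded projection to $Z$. The maps $\pi_Z\pi_Y$ and $\pi_Z$ coarsely agree. Also $d_Y(a,b)\le\kappa\,(i(a,b)+1)$ for a universal constant $\kappa$.

**(F2)** [Kl, Ha] For non-annular $Y$, the boundary of $\mathcal C(Y)$ is the set of minimal laminations filling $Y$. Curves converge to such a lamination $\nu$ exactly when all their Hausdorff accumulation points contain $\nu$. This holds if their intersection numbers with a fixed measure on $\nu$ tend to zero. If a Hausdorff limit of distinct curves has a minimal component filling a domain $Z$, possibly an annulus, then their projections to $Z$ are unbounded.

**(F3)** [BM] Any three markings have a *centroid*. This is a marking whose projection to every domain is uniformly close to all three sides of the corresponding geodesic triangle.

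Relative to $V$, call a domain $Y$ *free* if some meridian misses it, and a *hole* otherwise. We divide holes into four types:

- *compressible*: $Y$ contains a meridian (this includes $Y=S$);
- *product* or *twisted*: $Y$ is non-annular and incompressible, and is a horizontal boundary component of a product or twisted $I$-bundle $T\subset V$ with $\partial_hT\subset S$;
- *small*: all other holes, including all annular holes.

**(F4)** [MS, Theorem 1.1] If $Y$ is a small hole, then $\operatorname{diam}\pi_Y\mathcal D(V)\le60$.

For a bundle $T$, let $F\subset T$ be its zero section. In the twisted case, $Y\to F$ is a double cover, with deck involution $\tau$. Lemmas 3.1 and 3.3 are variants of arguments in [MS, §§11–12].

**Lemma 3.1.** *If $Y$ is product or twisted, then after isotopy some vertical annulus of $T$ lies in $S$. If $Y$ is twisted, every meridian has an arc in $Y$ that is isotopic to a lift of an embedded arc of $F$.*

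*Proof.* Push the boundary-parallel vertical annuli into $S$, and let $\mathbf A$ be the union of the other vertical annuli. Put a meridian $D$ in minimal position with the boundary of $\partial_hT$. Choose a spanning disk that meets $\mathbf A$ only in arcs. Let $H$ be an outermost half-disk, cut off by an arc $k$. If there are no arcs, let $H$ be the whole disk.

If $H$ lay outside $T$, then $H$ itself, or surgery of $\mathbf A$ along $H$, would give a meridian missing $Y$. The disk obtained by surgery is essential by minimal position if $k$ is inessential in $\mathbf A$, and because the annulus is not boundary parallel otherwise. So $H\subset T$.

Arrange that each spanning arc of $\partial H$ in a vertical annulus meets $\partial F$ once, that $k$ misses $\partial F$ if it is inessential, and that $H\cap F$ has no circles. If $H\cap F$ were empty, incompressibility of $\partial_hT$ would contradict either the minimal position or the essentiality of $D$. So $\partial H$ meets $\partial F$ at least twice. At most one of these points lies on $k$, so some vertical annulus lies in $S$.

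The arcs of $H\cap F$ cut off at least two outermost half-disks of $H$. One of them contains no inessential arc of $\mathbf A$. It gives a homotopy from a single horizontal arc of $D$ to an arc of $H\cap F$. ∎

Fix a vertical annulus in $S$, lying over a component $\partial_0F$ of $\partial F$. Each essential arc of $F$ with both ends on $\partial_0F$ then determines a *vertical meridian*, the boundary of its preimage in $T$.

**Lemma 3.2.** *If $Y$ is free or product, every interior curve of $Y$ is disjoint from a meridian. If $Y$ is compressible or twisted, some interior curve is.*

*Proof.* The free and compressible cases are immediate. In the product case, any nonperipheral curve of $F\cong Y$ misses an essential arc with both ends on $\partial_0F$. In the twisted case, a one-sided curve in $F$ misses such an arc, and its preimage is an interior curve of $Y$. ∎

If $Y$ is compressible, call a meridian *special* if it lies in $Y$. If $Y$ is twisted, call a meridian *special* if it is vertical.

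**Lemma 3.3.** *If $Y$ is compressible or twisted, every meridian $D$ is at bounded $d_Y$-distance from a special meridian. The bound depends only on $g$, and it is universal in the compressible case.*

*Proof.* In the twisted case, use Lemma 3.1. Arcs in $F$ have finitely many topological types, so each has bounded intersection with some essential arc having both ends on $\partial_0F$.

In the compressible case, fix an essential disk $\Delta$ with $\partial\Delta\subset Y$. Put $D$ in minimal position with $\partial Y$. We may assume $D\not\subset Y$. Let $o_1,\dots,o_n$ be the arcs of $D$ outside $Y$, in cyclic order.

Start with a disk bounded by $D$ and repeat the following step. Remove circles of intersection with $\Delta$ and bigons with $\partial\Delta$ inside $Y$. Then surger along an outermost half-disk of $\Delta$, keeping both resulting disks. The new disks can be made disjoint from the old system.

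A surgery joining an arc in $Y$ to itself creates a meridian in $Y$. Every other surgery refines the partition of the $o_j$ according to the disk containing them. This partition is noncrossing. Stop as soon as the system misses $\Delta$, or a meridian in $Y$ appears, or the partition has a singleton.

A noncrossing partition without singletons has a block containing two consecutive arcs $o_j,o_{j+1}$. The arc of $D\cap Y$ between them has not been surgered. So, when we stop, some original arc of $D\cap Y$ is disjoint from a meridian in $Y$, or from a meridian $D^*$ having just one arc in $Y$.

In the second case, the arc of $D^*$ is essential because $Y$ is a hole. Apply the step to $D^*$ alone. Either $D^*$ misses $\Delta$, or the surgery gives a meridian in $Y$ disjoint from $D^*$. In all cases, a meridian in $Y$ lies within distance two of $D\cap Y$ in the arc and curve graph. ∎

The *trace* of a special meridian is its intersection with $Y$, which is a curve or two disjoint arcs. For traces $a,b$ in minimal position, a *bicorn* is a nonperipheral curve or an essential arc formed from one subarc of $a$ and one subarc of $b$. We also count the components of $a$ and $b$ as bicorns.

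**Lemma 3.4.** *Any two special meridians are joined by a sequence of special meridians whose traces consist of bicorns of the original two traces, with consecutive terms at uniformly bounded $d_Y$-distance.*

*Proof.* In the twisted case, use the unicorn path [HPW] between the two arcs of $F$. Its arcs are essential and have both ends on $\partial_0F$. Consecutive arcs have bounded intersection, whether or not $F$ is orientable.

In the compressible case, use the nested surgeries of [MM3]. Let $\Delta,\Delta'$ be spanning disks meeting only in arcs, with boundaries in minimal position. If they intersect, begin with a surgery of $\Delta$ along an outermost half-disk of $\Delta'$.

Inductively we have an embedded disk $H\cup H'$, where $H\subset\Delta$ and $H'\subset\Delta'$ are cut off by a common arc $k$. If $H\cap\Delta'=k$, this disk can be made disjoint from $\Delta'$, and we are done. Otherwise choose another arc of $H\cap\Delta'$ that cuts off an outermost half-disk of $\Delta'$ away from $k$. Join that half-disk to the part of $H$ away from $k$.

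The new disk can be made disjoint from the previous one. Its boundary lies in $Y$, is essential by minimal position, and is nonperipheral since $Y$ is a hole. The half-disk $H$ shrinks at each step, so the process ends. ∎

## 4. Proof of Theorem C

### 4.1 Pairs of meridians with bounded intersection

Consider compression bodies $C$ with outer boundary $S$ and no spherical boundary. If $\mathcal D(C)\subset\mathcal D(C')$, then $C'$ is obtained from $C$ by compressing its inner boundary, and we write $C\subset C'$; see [BV]. Each compression lowers the sum of $2\,\mathrm{genus}-1$ over the inner boundary components. So chains have bounded length. Limits of compression bodies are used in a related way in [BJM].

**Lemma 4.1.** *Every sequence $C_k$ has a subsequence along which $\mathcal D(C_k)$ converges pointwise to some $\mathcal D(C)$, with $C\subset C_k$ for large $k$.*

*Proof.* Pass to a subsequence with pointwise limit $\mathcal S$. Let $\Delta\subset\mathcal S$ be a maximal multicurve, and let $C$ be obtained by compressing along it. Then $C\subset C_k$ for large $k$, so $\mathcal D(C)\subset\mathcal S$.

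We show that each $D\in\mathcal S$ lies in $\mathcal D(C)$, by induction on $i(D,\Delta)$. If this number is zero, use maximality. Otherwise, outermost surgery in $C_k$ splits $D$ into two meridians that meet $\Delta$ fewer times. Each consists of an arc of $D$ and an arc of $\Delta$, so there are finitely many possible pairs. Some pair occurs for infinitely many $k$. Both its curves lie in $\mathcal S$, and hence in $\mathcal D(C)$. So $D$ is null-homotopic in $C$. ∎

Let $\mathcal G_K$ be the graph whose vertices are the ordered filling pairs of curves $(a,b)$ with $i(a,b)\le K$. Join two pairs when each curve of one meets each curve of the other at most $K$ times. This graph is locally finite and has finitely many $\mathrm{MCG}(S)$-orbits of vertices. Let $\mathcal G_K(C,C')$ be the subgraph induced by $\mathcal D(C)\times\mathcal D(C')$.

**Proposition 4.2.** *If $d(V,W)\ge3$, the components of $\mathcal G_K(V,W)$ have size bounded in terms of $g$ and $K$.*

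*Proof.* Suppose not. Translate a sequence of components of growing size so that, along a subsequence, they share a vertex. Apply Lemma 4.1 to both sides. By local finiteness, the limit pair $(C,C')$ has an infinite component. This pair is contained in a splitting $(V,W)$ of distance at least three. Replace $(C,C')$ by a minimal subpair that still has an infinite component.

Choose distinct vertices $x_k$ of that component and mapping classes $g_k$ with $g_kx_k$ constant. A subsequence of $g_k(C,C')$ converges to a pair that has an infinite component and is eventually contained in $g_k(C,C')$. By minimality these containments are equalities. So the elements $g_k^{-1}g_l$, for large $k,l$, show that the stabilizer of $(C,C')$ in $\mathrm{MCG}(S)$ is infinite.

Put $N=C\cup_SC'\subset M$. If $N=M$, this contradicts Theorem B. Otherwise $N$ has boundary, and its splitting has distance at least three. A connected essential surface $P\subset N$ would bound that distance by $2-\chi(P)$ [Sc, Theorem 3.1]. So $N$ has no essential sphere, disk, annulus or torus.

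By Johannson's theorem [Joh], such a Haken manifold has finite mapping class group. Hence infinitely many elements of the stabilizer extend over $N$ so as to be the identity on $\partial N$. Extending by the identity on $M\setminus N$ shows that $G(V,W)$ is infinite, again contradicting Theorem B. ∎

### 4.2 A compactness lemma

Fix a non-annular surface $Y$ and a constant $B'$. Consider four traces $a,b,a',b'$ in $Y$, each represented in $\mathcal C(Y)$ by a vertex of its projection. For large $N$, call a vertex $x$ *$N$-deep* if:

- $x$ lies on a geodesic from $a$ to $b$;
- $(a|a')_x\ge N$ and $(b|b')_x\ge N$;
- $d_Z(a,b)\le B'$ for all proper domains $Z\subset Y$ with $d_Y(x,\partial Z)\le N/2$.

Here and below, annuli $Z\subset Y$ are nonperipheral.

**Lemma 4.3.** *The following hold, with constants independent of the traces.*

1. *For each $J$ there are $N,L$ with this property. If $x$ is $N$-deep, every sequence of bicorns from $a$ to $b$, or from $a'$ to $b'$, with steps of size at most $J$, comes within $L$ of $x$.*
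2. *For each $L$ there are $N,K$ with this property. If $x$ is $N$-deep, any two bicorns within $L$ of $x$, each belonging to $(a,b)$ or to $(a',b')$, intersect at most $K$ times.*

*Proof.* If either statement fails, take counterexamples $a_k,b_k,a_k',b_k',x_k$ with $N_k\to\infty$. Extend $a_k,b_k,x_k$ to markings and take a centroid, using (F3). After applying mapping classes and passing to a subsequence, the centroid is a fixed marking $\mu$.

Then $d_Y(\mu,x_k)$ is bounded. For each fixed proper domain $Z$, so are $d_Z(\mu,a_k)$ and $d_Z(\mu,b_k)$. By (F2), along a subsequence $a_k\to\nu^-$ and $b_k\to\nu^+$ in $\partial\mathcal C(Y)$. Since $(a_k|b_k)_{x_k}=0$, we have $\nu^-\ne\nu^+$. The conditions on Gromov products give $a_k'\to\nu^-$ and $b_k'\to\nu^+$.

*Claim. Any sequence $\gamma_k$ of bicorns of $(a_k,b_k)$, or of $(a_k',b_k')$, has a subsequence that is constant or converges to $\nu^-$ or $\nu^+$.*

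Fix a hyperbolic metric with geodesic boundary. Realize curves as geodesics and arcs as orthogeodesics. Subarcs of $a_k$ whose lengths tend to infinity accumulate on $\nu^-$, because it is the only minimal sublamination of a Hausdorff limit of the $a_k$. Likewise, long subarcs of $b_k$ accumulate on $\nu^+$.

The laminations $\nu^-$ and $\nu^+$ cross, while $\gamma_k$ is embedded. So the two subarcs forming $\gamma_k$ cannot both become long. Suppose the $\gamma_k$ are distinct. Their geodesic lengths then tend to infinity, so along a subsequence exactly one subarc becomes long, say the one in $a_k$. In the universal cover, longer and longer segments of the geodesic representative of $\gamma_k$ stay within bounded distance of this subarc. So every Hausdorff limit contains $\nu^-$. This proves the claim, the primed case being identical.

For (2), bicorns within $L$ of $x_k$ cannot converge to the boundary. They are constant along a subsequence, so their intersection numbers do not tend to infinity.

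For (1), fix $R$ much larger than $(\nu^+|\nu^-)_\mu+J$ and the hyperbolicity constant. In the $k$th sequence, take the first bicorn with $(\gamma_k|\nu^-)_\mu<R$. This product differs from $R$ by at most $J$ plus a hyperbolicity error. So no subsequence of $\gamma_k$ converges to $\nu^-$ or $\nu^+$. A subsequence is therefore constant, and remains at bounded distance from $x_k$. ∎

### 4.3 The induction

We prove Theorem C by induction on the complexity of $Y$. Put
$$e=d_Y(D,D')+d_Y(E,E')-d_Y(D,E)-d_Y(D',E').$$
The triangle inequality gives $e\le2\min\{d_Y(D,D'),d_Y(E,E')\}$. Suppose $e>120$. By (F4), $Y$ is small for neither handlebody.

If $Y$ is free or product for one side, Lemma 3.2 gives $d(V,W)\le2$. This settles annuli. If $Y\ne S$ is compressible for both sides, a component of $\partial Y$ gives $d(V,W)\le2$. So either $Y=S$, or $Y$ is twisted for one side and compressible or twisted for the other.

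By Lemma 3.3 we may take all four meridians to be special, changing $e$ by a bounded amount. Let $a,b,a',b'$ be the traces of $D,D',E,E'$, respectively.

As $x$ moves along a geodesic from $a$ to $b$, the product $(a|a')_x$ is nondecreasing, starts at zero, and changes by at most one at each step. Also
$$(a|a')_x+(b|b')_x\ge e/2-O(1),$$
and the second term vanishes at $b$. So for any $N$ there are $\ell\ge e/2-2N-O(1)$ consecutive vertices $x_1,\dots,x_\ell$ at which both products are at least $N$.

Suppose $d_Y(x_j,\partial Z)\le N/2$, with $N$ large. Geodesics $[a,a']$ and $[b,b']$ stay at distance at least $N$ from $x_j$, so all their vertices cut $Z$. By (F1), $d_Z(D,E)$ and $d_Z(D',E')$ are bounded. The induction hypothesis then bounds $d_Z(a,b)$ by a constant $B'$ depending only on $g$. So each $x_j$ is $N$-deep.

Choose $N$ large enough for both parts of Lemma 4.3. Together with Lemma 3.4, that lemma gives special meridians $D_j\in\mathcal D(V)$ and $E_j\in\mathcal D(W)$ within a uniform distance $L$ of $x_j$. It also bounds the pairwise intersection numbers of the traces of $D_j,E_j,D_{j+1},E_{j+1}$.

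We next bound the intersection numbers in $S$. A meridian in $Y$ meets other meridians only in $Y$. Two vertical meridians of the same bundle can be taken to meet only in $Y$, with their traces in minimal position. The same is true of vertical meridians of $V$ and $W$ that use different annuli of $S\setminus Y$.

In the remaining case, $Y$ is twisted for both sides, and both use the same annulus, with core $\delta$. Any other boundary component of $Y$ would miss both $D_j$ and $E_j$. So $Y$ is the complement of this annulus. As $Y$ is incompressible, the annulus is a hole for both sides, and both disk sets have projections to it of diameter at most $60$.

Replace $W$ by its image under a power $T_\delta^n$ of the Dehn twist, chosen so that these two projections are more than $10$ apart but a universally bounded distance apart. The new splitting still has distance at least three. Indeed, a curve disjoint from a meridian of each side cannot cross $\delta$, by the separation of the projections. If it misses $\delta$, it is fixed by $T_\delta$, and so gives $d(V,W)\le2$ for the original splitting. Now replace $E_j$ by $T_\delta^nE_j$. The traces are unchanged and the relative twisting is bounded, so the intersection numbers in $S$ are bounded.

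In every case, the pairs $(D_j,E_j)$ lie in one component of $\mathcal G_K$ for a splitting of distance at least three, where $K$ depends only on $g$. At least $\ell/(2L+1)$ of them are distinct. Proposition 4.2 bounds $\ell$, and hence $e$. ∎

## 5. The algorithm

### 5.1 An effective compactification

Use Dehn–Thurston coordinates on the space $\mathcal{ML}(S)$ of measured laminations. Intersection number is a computable continuous function in these coordinates: it is computable at rational points and satisfies an explicit Lipschitz estimate on bounded sets [LS].

Fix a finite filling system of curves $\mu$, and put $|\lambda|=i(\lambda,\mu)$. Define
$$\mathcal X=\{(c/|c|,\,1/|c|): c\text{ a curve}\}\ \cup\ \{(\lambda,0):|\lambda|=1\}\ \subset\ \mathcal{ML}(S)\times[0,1].$$
This space is compact, and its isolated points are the curves. For $x=(\lambda,\varepsilon)$, write $\varepsilon(x)=\varepsilon$ and $i(x,\cdot)=i(\lambda,\cdot)$. Fixed curves appearing in formulas below are not normalized. For non-annular $Y$, let $\mathcal X(Y)$ consist of the points supported in $Y$ with no peripheral leaves.

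A subset of $\mathcal X^n$ is *effectively closed* if one can enumerate rational open boxes whose union is its complement in the coordinate space. Both $\mathcal X$ and $\mathcal X(Y)$ are effectively closed. The class is preserved by:

- imposing non-strict inequalities between computable continuous functions;
- deleting a decidable set of curves;
- finite unions, products, and computably enumerated intersections;
- projection along a factor $\mathcal X$, by compactness.

If an effectively closed set is empty, this can be verified in finite time, because finitely many of the enumerated boxes cover a fixed compact box containing $\mathcal X^n$.

The type of a domain $Y$ relative to $V$ is decidable, as follows. By the loop theorem, $Y$ is a hole exactly when each component of $\overline{S\setminus Y}$ is $\pi_1$-injective in $V$. A hole is compressible exactly when it is not $\pi_1$-injective.

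An incompressible non-annular hole is product exactly when $\pi_1Y$ is conjugate in $\pi_1V$ into the group of a component of $\overline{S\setminus Y}$. It is twisted exactly when $\pi_1Y$ is properly contained in its normalizer. These conditions are clearly necessary. Conversely, each gives an essential homotopy of $Y$ in the pair $(V,S\setminus\partial Y)$, so $Y$ lies in the characteristic $I$-bundle by the enclosing theorem [JS, Joh].

All these conditions on finitely generated subgroups of a free group are decidable by Stallings folding. In the twisted case, exhaustive search then finds the bundle and its involution $\tau$.

### 5.2 Admissible laminations

Let $\nu$ be a minimal lamination filling a domain $Y$, where $Y$ is an annulus if $\nu$ is a curve. Call $\nu$ *$V$-admissible* if one of the following holds:

- $Y$ is free or product for $V$;
- $Y$ is compressible or twisted for $V$, and $\nu$ is a limit of points of $\pi_Y\mathcal D(V)$.

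**Lemma 5.1.** *If $\nu$ is both $V$-admissible and $W$-admissible, then $d(V,W)\le2$.*

*Proof.* If $Y$ is free or product for one side, use Lemma 3.2. Otherwise choose $D_k'\in\mathcal D(V)$ and $E_k'\in\mathcal D(W)$ whose projections converge to $\nu$. For fixed $D$ and $E$,
$$d_Y(D,D_k')+d_Y(E,E_k')-d_Y(D_k',E_k')\to\infty.$$
By Theorem C, $d(V,W)\le2$. ∎

**Proposition 5.2.** *Given $V$ and $K\ge0$, one can construct an effectively closed set $\mathcal L_K(V)\subset\mathcal X$ such that:*

1. *it contains every curve that meets some meridian of $V$ at most $K$ times;*
2. *if $x\in\mathcal L_K(V)$ and $\varepsilon(x)=0$, every minimal component of $x$ is $V$-admissible.*

*Proof.* Fix a meridian $D_0$. Put $m=\kappa(K+1)$, where $\kappa$ is a sufficiently large universal integer. Enumerate the holes of $V$, and impose one condition on $x$ for each.

*Annular holes.* Let $\delta$ be the core. Let $t_\delta$ be its twist coordinate in a system of Dehn–Thurston coordinates having $\delta$ as a pants curve. Require that $x$ be the isolated point $\delta$, or that
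$$|t_\delta(x)|\le(|t_\delta(D_0)|+m)\,i(x,\delta).$$

For curves $c$ crossing $\delta$, the ratio $t_\delta(c)/i(c,\delta)$ measures the annular projection up to a universal error. For curves other than $\delta$ that miss $\delta$, we have $t_\delta=0$. So the curves in (1) satisfy the condition, by (F1) and (F4). A point with $\varepsilon(x)=0$ that has $\delta$ as a component violates it, since the left side is positive and the right side is zero.

*Non-annular holes.* Impose no condition for product holes. For the other types, define an effectively closed set $\mathcal A(Y)\subset\mathcal X(Y)$ as follows.

- If $Y$ is small, let $\mathcal A(Y)$ be a single curve of $\pi_Y(D_0)$.
- If $Y$ is twisted, let $\mathcal A(Y)=\{y: i(y,\tau y)\le\kappa\,\varepsilon(y)^2\}$. Here $\tau$ acts on the lamination without renormalizing.
- If $Y$ is compressible, let $y\in\mathcal A(Y)$ when, for every meridian $G\subset Y$, there is $z\in\mathcal X(Y)$ that is a meridian or has $\varepsilon(z)=0$, and that satisfies
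$$i(z,G)=0,\qquad i(z,y)\le\tfrac12\,\varepsilon(z)\,i(G,y).$$

Every meridian projects within a universal distance of a curve in $\mathcal A(Y)$. For small holes this is (F4). For twisted holes it follows from Lemma 3.1, because a lift of an embedded arc is disjoint from its image under $\tau$.

For compressible holes it follows from Lemma 3.3, because every meridian $G'\subset Y$ belongs to $\mathcal A(Y)$. To see this, take $z=G$ if $i(G,G')=0$. Otherwise surger $G$ along an outermost half-disk of a disk bounded by $G'$. One of the two resulting meridians meets $G'$ at most $\frac12i(G,G')$ times, and serves as $z$.

Now require that $x$ have zero intersection with a fixed finite system of curves filling $Y$, or that there exist $y_0,\dots,y_m\in\mathcal X(Y)$ with
$$i(y_0,x)\le\varepsilon(y_0)\,i(\partial Y,x),\qquad i(y_j,y_{j+1})\le2\,\varepsilon(y_j)\,\varepsilon(y_{j+1}),\qquad y_m\in\mathcal A(Y).$$
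This condition is effectively closed. If a curve $c$ as in (1) cuts $Y$, take $y_0\in\pi_Y(c)$, which meets $c$ at most $i(\partial Y,c)$ times. Continue by a path in $\mathcal C(Y)$ to $\mathcal A(Y)$, repeating vertices if necessary. This proves (1).

For (2), suppose $x$ has a minimal component $\nu$ filling such a hole $Y$. Then $i(\partial Y,x)=0$, so $i(y_0,x)=0$. Thus $y_0$ has support $\nu$ and $\varepsilon(y_0)=0$. Inductively, the same holds for every $y_j$. (This is Kobayashi's argument that curve graphs have infinite diameter; see [MM1].) In particular $y_m$ is not a curve, so $Y$ is not small.

Suppose $Y$ is compressible, and apply the definition of $\mathcal A(Y)$ to $y_m$. A witness $z$ with $\varepsilon(z)=0$ would have support $\nu$, contradicting $i(z,G)=0$. So $z$ is a meridian whose intersection with $y_m$ is at most half that of $G$. Iterating gives meridians that converge to $\nu$, by (F2).

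Suppose $Y$ is twisted. Then $i(y_m,\tau y_m)=0$, so $\tau\nu=\nu$, and $y_m+\tau y_m$ descends to a measured lamination on $F$. Take a geodesic ray that starts on $\partial_0F$ and runs out a spike of the adjacent complementary region. Follow it until its second intersection with a short transversal $J$. Return along $J$ to the first intersection, and then go back alongside the ray.

This gives an embedded arc with both ends on $\partial_0F$, whose measure is at most that of $J$. The arc is essential when $J$ is short, because distinct lifts of the ray from one boundary line stay a definite distance apart. Shrinking $J$ gives vertical meridians whose projections converge to $\nu$. ∎

### 5.3 Proof of Theorem A

Let $\mathcal L(V)$ be $\mathcal L_0(V)$ with the isolated points that are cores of annular holes deleted. It is effectively closed and contains every curve disjoint from a meridian. Every minimal component of every point of $\mathcal L(V)$ is $V$-admissible. Define $\mathcal L(W)$ in the same way.

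For $n\ge2$, consider the effectively closed set
$$\mathcal P_n=\{(x_1,\dots,x_{n-1})\in\mathcal X^{n-1}:\ x_1\in\mathcal L(V),\ x_{n-1}\in\mathcal L(W),\ i(x_j,x_{j+1})=0\text{ for all }j\}.$$

*Claim: $\mathcal P_n\neq\emptyset$ if and only if $d(V,W)\le n$.*

A path of length at most $n$ between the disk sets gives a point of $\mathcal P_n$, after repeating vertices if necessary.

Conversely, take a point of $\mathcal P_n$ and choose a minimal component of each $x_j$. Consecutive components are equal or disjoint. Delete consecutive repetitions to obtain $\nu_1,\dots,\nu_p$, with $p\le n-1$. The lamination $\nu_1$ is $V$-admissible, and $\nu_p$ is $W$-admissible.

If $p=1$, Lemma 5.1 gives $d\le2\le n$. If $p\ge2$, the domains $Y_j$ filled by consecutive $\nu_j$ can be realized disjointly. Choose an interior curve $c_j$ of each $Y_j$. By Lemma 3.2, we can take $c_1$ disjoint from a meridian of $V$, and $c_p$ disjoint from a meridian of $W$. Thus $d\le p+1\le n$, and the claim holds.

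To decide whether $d\le n$, run two searches in parallel. The first enumerates paths of length at most $n$ in $\mathcal C(S)$, and tests whether their endpoints are trivial in $\pi_1V$ and $\pi_1W$, respectively. The second looks for a finite verification that $\mathcal P_n$ is empty. By the claim, exactly one search succeeds.

Do this for $n=2,3,\dots$ and output the first $n$ with $d\le n$. The output is $\max\{d,2\}$. The constants of Section 4 enter only the proof of termination, so a single algorithm works in all genera. ∎

### 5.4 Proof of Corollary D

(1) In both cases distance one does not occur [CG], so it suffices to decide reducibility.

By the theorems of Haken, Waldhausen and Bonahon–Otal, together with geometrization, a genus two splitting is reducible exactly when $M$ is reducible or has cyclic fundamental group. These conditions are decidable; see [AFW].

For a non-Haken hyperbolic manifold, Colding, Gabai and Ketover [CGK] construct the finite list of all irreducible splittings. Search in parallel for a common meridian and for a homeomorphism to a splitting on that list.

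(2) Suppose $d(V,W)\ge3$, and fix $K$. By Proposition 5.2 and Lemma 5.1, the compact set $\mathcal L_0(V)\cap\mathcal L_K(W)$ has no point with $\varepsilon=0$. We can therefore find an integer $N$ for which it misses $\{\varepsilon\le1/N\}$. This bounds $|D|$ for every meridian $D$ of $V$ that meets a meridian of $W$ at most $K$ times. Doing the same on the other side, we can list all the finitely many pairs $(D,E)\in\mathcal D(V)\times\mathcal D(W)$ with $i(D,E)\le K$.

Given a second splitting of distance at least three, choose meridians $D',E'$ of its two sides and put $K=i(D',E')$. Any homeomorphism to $(V,W)$ respecting the order of the sides sends $(D',E')$ to a pair on the list. These pairs fill, so only finitely many mapping classes do this, and they can be found by comparing the cell decompositions that the pairs define. Test each for extension over both handlebodies, and repeat with the sides exchanged. Taking the two splittings equal computes $G(V,W)$. ∎
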